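\documentclass[11pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{The endpoint maximal estimate for the $k$-plane transform}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The maximal $k$-plane transform is shown to map $L^{n/k,1}(\R^n)$ into $L^n$ of the Grassmannian whenever $2\le k\le n-1$. This extends the endpoint theorems of Oberlin--Stein and Drury from $k>n/2$ to every dimension in which they can hold, and it proves R.~Oberlin's conjecture on this operator in its full range. A local estimate with arbitrarily small loss is combined with a power gain for sets that concentrate in no ellipsoid. A sparse decomposition in the space of ellipsoids and a dyadic sum then remove the loss. The one deep input is the Kakeya maximal estimate for lines, which follows from the recent work on Euclidean local smoothing.
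\end{abstract}

\section{Introduction}

A set of small volume can have large sections for two reasons. It may be flat, in which case the large sections occur in a narrow range of directions. It may also be a heavily overlapping union of thin plates that point in many directions. Flat sets fix the exponents in any inequality between sections and volume. Overlap is the Besicovitch phenomenon, and for lines it rules out such an inequality altogether.

Let $G(n,k)$ be the Grassmannian of $k$-dimensional subspaces of $\R^n$, with its invariant probability measure. For a Borel function $f$ on $\R^n$, the maximal $k$-plane transform is
\[
 \cN f(\pi)=\sup_{y\in\R^n}\int_{\pi+y}|f|,\qquad \pi\in G(n,k),
\]
where the integral is taken with $k$-dimensional Lebesgue measure. The planes are neither truncated nor thickened. We determine the Lorentz spaces $L^{p,r}$ that $\cN$ maps into a Lebesgue space.

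\begin{theorem}\label{thm:main}
Let $1\le k\le n-1$, $1<p<\infty$ and $1\le q,r\le\infty$. The estimate
\[
 \norm{\cN f}_{L^q(G(n,k))}\le C\norm f_{L^{p,r}(\R^n)}
\]
holds with a finite constant independent of $f$ if and only if
\begin{equation}\label{eq:region}
 k\ge2,\qquad p=\frac nk,\qquad r=1,\qquad q\le n.
\end{equation}
\end{theorem}

The conditions in \eqref{eq:region} come from Besicovitch sets, dilation, a logarithmic modification of $|X|^{-k}$, and thin plates, respectively. Their sufficiency amounts to the affine invariant inequality
\begin{equation}\label{eq:sets}
 \int_{G(n,k)}\sup_y|E\cap(\pi+y)|^n\dd\pi\le C_n|E|^k
 \qquad(2\le k\le n-1)
\end{equation}
for all Borel sets $E\subset\R^n$. With $y=0$ in place of the supremum, this is the inequality of Busemann--Straus and Grinberg, up to the constant \cite{BS,grinberg}.

D.~Oberlin and Stein proved the endpoint estimate for hyperplanes in dimensions $n\ge3$ \cite{OS}. The Fourier transform reaches every $k>n/2$, as in the work of Falconer \cite{falconer} and Drury \cite{drury84}. One bounds the integrals of $f$ over translates of $\pi$ by $\int_{\pi^\perp}|\widehat f|$ and uses the Hausdorff--Young inequality on $L^{n/k,1}$, which requires $n/k<2$. For general $k$, the mixed norm estimates of Drury and Christ cover $p\le(n+1)/(k+1)$, with a finite norm in $y$ \cite{drury83,christ84}. Bourgain obtained local bounds for $\cN$ in some cases with $k\le n/2$ by combining Kakeya estimates with $L^2$ smoothing \cite{bourgain}. R.~Oberlin developed this into a recursion in $k$ \cite{oberlin07,oberlin10}. He conjectured the first assertion of the following consequence of Theorem~\ref{thm:main} \cite[Conjecture~1.1]{oberlin07}.

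\begin{theorem}\label{thm:oberlin}
Let $2\le k\le n-1$.
\begin{enumerate}
\item[(i)] If $n/k<p<\infty$ and $1\le q\le kp$, then $\norm{\cN f}_{L^q(G(n,k))}\le C_{n,p}\norm f_{L^p(\R^n)}$ for all $f$ supported in the unit ball.
\item[(ii)] If $f\in L^{n/k,1}(\R^n)$, then for almost every $\pi$ the integral $\int_{\pi+y}f$ converges absolutely for every $y$ and is continuous in $y$.
\end{enumerate}
\end{theorem}

The local smoothing theorem of OpenAI \cite{openai}, of which \cite{wang} is an exposition, implies the Kakeya maximal conjecture in every dimension. Oberlin's recursion then gives local bounds for $\cN$ for all $k\ge2$. In particular, a set containing a $k$-plane in every direction has positive measure, as noted in \cite{BFK}. The recursion does not give the optimal output exponent, and it does not reach $p=n/k$. Moreover, the Kakeya estimate really does lose an unbounded factor as the tubes become thin, whereas \eqref{eq:sets} allows no loss in either the thickness or the diameter of $E$. To our knowledge, Theorem~\ref{thm:main} is new for all $2\le k\le n/2$. We deduce it from a stronger estimate, which says that only sets with a large part in one ellipsoid come close to equality in \eqref{eq:sets}.

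\begin{theorem}[Gain from non-concentration]\label{thm:gain}
Let $2\le k\le n-1$. There exist $\theta>0$ and $C<\infty$, depending only on $n$, such that every Borel set with $0<|E|<\infty$ satisfies
\[
 \norm{\cN\one_E}_{L^n(G(n,k))}
 \le C|E|^{k/n}\Bigl(\sup_{\cB}\frac{|E\cap\cB|}{|E|}\Bigr)^{\theta},
\]
where $\cB$ ranges over all ellipsoids of volume $|E|$.
\end{theorem}

The plan of the proof comes from Chung's treatment of the Knapp line for the sphere \cite{chung}. There, an estimate arbitrarily close to the critical one is made uniform under rescaling, with the help of Tao's sparse families \cite{tao}. An elementary transverse estimate supplies a fixed gain that outweighs the small loss, and a geometric series gives the exact exponent. In our problem the rescalings form the whole affine group. Ellipsoids take the place of caps, and the series runs over the degree of concentration of $E$.

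The local estimate uses the Kakeya inequality in $\R^{n-k+1}$ once for each coordinate of a plane. At the $j$-th step we project along the first $j-1$ directions of the plane and slice in the last $k-j$ coordinates. The product of the $k$ resulting inequalities has exactly the exponents of \eqref{eq:sets}. The bookkeeping is a pigeonholed form of the chain rule for entropy, in the spirit of \cite{CC}.

The second step contains information with no counterpart for $k=1$. Near equality, a typical point of $E$ lies on rich lines in a large proportion of all the available directions. Drury's change of variables along a bush \cite{drury83} and the Loomis--Whitney inequality \cite{LW} then force convex structure, which we assemble into an ellipsoid. This part follows the pattern of Christ's analysis of quasiextremals \cite{christ11}.

Finally, we split a set of measure one into pieces indexed by $N=2^j$. Each piece is covered by $N$ ellipsoids of volume one and has measure at most $2/N$ in any such ellipsoid. Stovall used a decomposition of this kind for the hyperbolic paraboloid \cite{stovall}. Sparse families confine a piece to scales below a power of $N$, and Bourgain's smoothing argument disposes of scales below a negative power of $N$. The Kakeya loss is therefore $N^\epsilon$, against a gain of $N^{-c}$.

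\subsection*{Conventions and organization}

Sets and functions on Euclidean spaces are Borel. The set $\{\cN f>\lambda\}$ is a projection of a Borel set and hence measurable. We write $|A|$ for Lebesgue measure in the space or plane in which $A$ is considered, $B(0,R)$ for an open ball, and $d=n-k$. Constants $C$, and those implicit in $\lesssim$ and $\asymp$, depend only on $n$ and on any subscripts.

A \emph{unit ellipsoid} is a closed ellipsoid of volume one with arbitrary centre. Put
\[
 \beta(E)=\sup\{|E\cap\cB|:\cB\text{ a unit ellipsoid}\}.
\]
By John's theorem, a convex body $\cC$ of volume at most $L$, where $L\ge1$, is covered by $O(L)$ unit ellipsoids. Thus
\begin{equation}\label{eq:john}
 |E\cap\cC|\lesssim L\beta(E).
\end{equation}

Section~\ref{sec:nec} treats necessity and affine invariance, and Section~\ref{sec:inputs} records the analytic inputs. The transverse argument for lines is in Section~\ref{sec:lines}, and the local estimate for planes is in Section~\ref{sec:local}. Section~\ref{sec:global} removes the loss and proves the three theorems.

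\section{Necessary conditions and affine invariance}\label{sec:nec}

The four obstructions are classical, and we include them to make the characterization complete.

\begin{proposition}\label{prop:nec}
The estimate of Theorem~\ref{thm:main} implies \eqref{eq:region}.
\end{proposition}

\begin{proof}
Replacing $f$ by $f(\cdot/a)$ multiplies the two sides by $a^k$ and $a^{n/p}$. Hence $p=n/k$. The function
\[
 f(X)=(2+|X|)^{-k}\bigl(\log(2+|X|)\bigr)^{-1}
\]
belongs to $L^{n/k,r}$ for every $r>1$ and has infinite integral over every $k$-dimensional subspace. Hence $r=1$. For the plate $E=[-1,1]^k\times[-\delta,\delta]^d$ we have $\cN\one_E\gtrsim1$ on a set of measure $\gtrsim\delta^{kd}$. Thus $\delta^{kd/q}=O(\delta^{kd/n})$ as $\delta\to0$, and $q\le n$. Finally, there are open sets $E$ of arbitrarily small measure that contain a unit segment in every direction \cite[Chapter~11]{mattila}. They satisfy $\cN\one_E\ge1$ when $k=1$.
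\end{proof}

At $q=n$ the estimate is invariant under all affine maps. We need this also for
\[
 \cN(f_1,f_2)(\pi)=\sup_y\min_{i=1,2}\int_{\pi+y}|f_i|,
\]
which equals $\cN f$ when $f_1=f_2=f$.

\begin{lemma}\label{lem:affine}
If $g$ is an invertible affine map with linear part $A$, then
\[
 \norm{\cN(f_1\circ g,f_2\circ g)}_n=|\det A|^{-k/n}\norm{\cN(f_1,f_2)}_n .
\]
\end{lemma}

\begin{proof}
Let $J_A(\pi)$ be the Jacobian of $A|_\pi$. Then
\begin{equation}\label{eq:affine}
 \cN(f_1\circ g,f_2\circ g)(\pi)=J_A(\pi)^{-1}\cN(f_1,f_2)(A\pi).
\end{equation}
The differential of $\pi\mapsto A\pi$ sends $T\in\operatorname{Hom}(\pi,\R^n/\pi)$ to $ATA^{-1}$. The map induced by $A$ on $\R^n/\pi$ has Jacobian $|\det A|/J_A(\pi)$. Hence $\pi\mapsto A\pi$ has Jacobian
\[
 J_A(\pi)^{-d}\bigl(|\det A|/J_A(\pi)\bigr)^k=|\det A|^kJ_A(\pi)^{-n}.
\]
Raise \eqref{eq:affine} to the power $n$ and change variables.
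\end{proof}

The rest of the paper concerns sufficiency, and we assume $2\le k\le n-1$.

\section{The Kakeya estimate and smoothing for graphs}\label{sec:inputs}

Write points of $\R^n$ as $X=(t,x)\in\R^k\times\R^d$, and let $Q=[-1,1]^d$. We identify $Q^k$ with the set of matrices $M$ with columns $m_1,\dots,m_k\in Q$, and put
\[
 \cS f(M,y)=\int_{\R^k}f(t,y+Mt)\dd t,\qquad
 \cM f(M)=\sup_{y\in\R^d}\cS|f|(M,y).
\]
Choosing a largest Pl\"ucker coordinate shows that, after a permutation of the coordinates, every $\pi$ is the graph of some $M\in Q^k$. In each of these charts $\mathrm d\pi\asymp\mathrm dM$, and the measure on a plane is comparable to $\mathrm dt$. A bound for $\norm{\cM f}_{L^n(Q^k)}$ whose hypotheses are invariant under permutations therefore gives the same bound for $\norm{\cN f}_n$.

Let $\phi_\delta$ be the uniform probability density on $\{w\in\R^d:|w|\le\delta\}$. For $g$ on $\R^{1+d}$, define
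\[
 \cK_{R,\delta}g(m)=\sup_{z\in\R^d}\int_{-R}^R\int_{\R^d}|g(u,z+um+w)|\phi_\delta(w)\dd w\dd u .
\]
The following estimate is the only place where we rely on recent preprints.

\begin{theorem}[Kakeya maximal estimate, \cite{openai}]\label{thm:kakeya}
For $0<\delta\le R$ and $\epsilon>0$,
\[
 \norm{\cK_{R,\delta}g}_{L^{d+1}(Q)}\lesssim_\epsilon(R/\delta)^\epsilon\norm g_{L^{d+1}(\R^{1+d})}.
\]
\end{theorem}

\begin{proof}
Let $g_\delta^*(e)$ be the supremum of the averages of $|g|$ over tubes of length one, radius $\delta$ and direction $e$. The usual form of the estimate is
\begin{equation}\label{eq:kakeya}
 \norm{g^*_\delta}_{L^{d+1}(S^d)}\lesssim_\epsilon\delta^{-\epsilon}\norm g_{d+1}\qquad(0<\delta\le1).
\end{equation}
For $d=1$ it is due to C\'ordoba \cite{cordoba}. For $d\ge2$, the Fourier extension operator maps $L^q(S^d)$ to $L^q(\R^{d+1})$ for all $q>2(d+1)/d$, by \cite[Corollary~9.3]{openai}; see also \cite[Theorem~1.1]{chung}. This implies \eqref{eq:kakeya} by the standard randomization argument \cite{bourgain}, \cite[Chapter~22]{mattila}.

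When $R=1$, the region of integration in $\cK_{1,\delta}g(m)$ is covered by $O(1)$ tubes of direction $(1,m)$. This proves the case $R=1$, and dilation gives the general case.
\end{proof}

Since $k\ge2$, a second direction in the plane is available to smooth the function before Theorem~\ref{thm:kakeya} is applied. The next lemma is a version of the argument in \cite{bourgain} and \cite[Section~3]{oberlin07}. Convolutions with $\phi_\delta$ act in the variable $x$ only, and $f_\delta=f*\phi_\delta*\phi_\delta$.

\begin{lemma}\label{lem:smooth}
If $|f|\le\one_{B(0,R)}$ and $0<\delta\le R$, then
\[
 \Bigl\|\sup_y|\cS(f_{\delta/2}-f_\delta)(\cdot,y)|\Bigr\|_{L^n(Q^k)}\lesssim R^k(\delta/R)^{1/(2n)}.
\]
\end{lemma}

\begin{proof}
By dilation, take $R=1$. Denote the supremum by $S(M)$. Since $S\lesssim1$ and $d+1\le n$, it suffices to prove
\begin{equation}\label{eq:smooth}
 \int_{Q^k}S^{d+1}\dd M\lesssim\delta^{1/2}.
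\end{equation}
Minkowski's inequality in $t_3,\dots,t_k\in[-1,1]$ reduces \eqref{eq:smooth} to the case $k=2$ with the same $d$. In that case put
\[
 g=f*(\phi_{\delta/2}-\phi_\delta),\qquad g^m(u,x)=\int_\R g(u,s,x+sm)\dd s .
\]
Then $f_{\delta/2}-f_\delta=g*(\phi_{\delta/2}+\phi_\delta)$, so
\[
 S(M)\le\cK_{1,\delta/2}g^{m_2}(m_1)+\cK_{1,\delta}g^{m_2}(m_1).
\]
As $|g^m|\lesssim1$ and $d+1\ge2$, Theorem~\ref{thm:kakeya} gives
\[
 \int_{Q^2}S^{d+1}\dd M\lesssim\delta^{-1/2}\int_Q\norm{g^m}_2^2\dd m .
\]
Let $\widehat g(u,\sigma,\xi)$ be the Fourier transform of $g$ in $(s,x)$. The Fourier transform of $g^m$ in $x$ is $\widehat g(u,-m\cdot\xi,\xi)$. The image of Lebesgue measure on $Q$ under $m\mapsto-m\cdot\xi$ has density $O(|\xi|^{-1})$. Also
\[
 |\widehat{\phi_{\delta/2}}(\xi)-\widehat{\phi_\delta}(\xi)|^2\lesssim\min\{1,\delta|\xi|\}^2\le\delta|\xi|.
\]
Plancherel's theorem now yields
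\[
 \int_Q\norm{g^m}_2^2\dd m\lesssim\iiint|\xi|^{-1}|\widehat g(u,\sigma,\xi)|^2\dd u\dd\sigma\dd\xi\lesssim\delta\norm f_2^2\lesssim\delta,
\]
which proves \eqref{eq:smooth}.
\end{proof}

We turn to the elementary estimates that produce the gain.

\section{A transverse argument for lines}\label{sec:lines}

Given a parameter $K\ge1$, write $a\lessapprox b$ if $a\le CK^Cb$, and $a\approx b$ if both $a\lessapprox b$ and $b\lessapprox a$.

\subsection{Selection of a simplex}

For affinely independent points $z=(z_0,\dots,z_l)$ in $\R^l$, put
\[
 J(z)=|\det(z_1-z_0,\dots,z_l-z_0)|,\qquad
 \Delta(z)=\Bigl\{\sum_ic_iz_i:\sum_ic_i=1,\ |c_i|\le1\Bigr\}.
\]
The convex bodies $\Delta(z)$ and $\Delta(z)-\Delta(z)$ have volumes that are constant multiples of $J(z)$. The next lemma will be applied first to slopes and later to points of a plane.

\begin{lemma}\label{lem:simplex}
Let $\mu$ be a Borel measure of mass at most one on a Euclidean space. Let $\nu$ be normalized Lebesgue measure on a set $\Theta\subset\R^l$ with $0<|\Theta|<\infty$, and suppose $(\mu\times\nu)(F)\ge\kappa>0$. There are affinely independent $z_0,\dots,z_l\in\Theta$ such that the set
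\[
 Z=\{\xi:(\xi,z_i)\in F\text{ for }0\le i\le l\}
\]
satisfies
\[
 \mu(Z)\ge(\mu\times\nu)\bigl(F\cap(Z\times\Delta(z))\bigr)\ge\frac{\kappa^{l+2}}{l+2}.
\]
\end{lemma}

\begin{proof}
By H\"older's inequality, the set of $(\xi,z_0,\dots,z_{l+1})$ with all $(\xi,z_i)\in F$ has $\mu\times\nu^{l+2}$ measure at least $\kappa^{l+2}$. By symmetry, on a part of measure at least $\kappa^{l+2}/(l+2)$ the points $z_0,\dots,z_l$ span a simplex of largest volume among the $l+2$ possible ones. This volume is almost surely positive, and Cramer's rule gives $z_{l+1}\in\Delta(z_0,\dots,z_l)$. Fix $z_0,\dots,z_l$ by Fubini's theorem.
\end{proof}

\subsection{Sets with many rich lines}

Write $t=(u,s)\in\R\times\R^{k-1}$. For $H\subset\R^n$ and $X=(u,s,x)$, put
\[
 H^s=\{(u',x'):(u',s,x')\in H\},\qquad
 \ell_H(X,m)=|\{r\in\R:(u+r,x+rm)\in H^s\}|.
\]
Suppose that many points of $H$ lie on rich lines with many slopes from one set $\Theta$, and that the slices $H^s$ are about as small as this permits. We show that a large part of $H$ has all its fibres over $\R^k$ in translates of one convex body.

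\begin{lemma}\label{lem:lines}
Let $K\ge1$, $\tau>0$, $H\subset\R^n$ and $\Theta\subset\R^d$, with $0<\omega=|\Theta|<\infty$. Put
$F=\{(X,m)\in H\times\Theta:\ell_H(X,m)\ge\tau\}$, and assume
\begin{equation}\label{eq:line-hyp}
 |H|\le1,\qquad\sup_s|H^s|\le K\omega\tau^{d+1},\qquad|F|\ge\omega/K .
\end{equation}
Then there are a set $A\subset\R^k$, a Borel map $\gamma:A\to\R^d$ and a convex body $V=-V\subset\R^d$ such that
\[
 |A|\lessapprox(\omega\tau^d)^{-1},\qquad|V|\lessapprox\omega\tau^d,\qquad
 |\{(t,x)\in H:t\in A,\ x\in\gamma(t)+V\}|\gtrapprox1 .
\]
\end{lemma}

\begin{proof}
\emph{The lengths.}
For fixed $X=(u,s,x)$, the map $(r,m)\mapsto(u+r,x+rm)$ is injective for $r\ne0$ and has Jacobian $|r|^d$. With $h=(4K^2)^{1/d}\tau$, it follows that
\[
 \int_\Theta\int_{|r|>h}\one_{H^s}(u+r,x+rm)\dd r\dd m\le h^{-d}|H^s|\le\frac{\omega\tau}{4K}.
\]
The inner integral thus exceeds $\tau/2$ on a subset of $H\times\Theta$ of measure at most $\omega/(2K)$. Removing this subset from $F$ leaves a set $F_1$ with $|F_1|\ge\omega/(2K)$ on which
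\begin{equation}\label{eq:near}
 |\{r\in[-h,h]:(u+r,x+rm)\in H^s\}|\ge\tau/2 .
\end{equation}

\smallskip
\emph{The slopes.}
Apply Lemma~\ref{lem:simplex} to $F_1$, with $l=d$ and with $\mu$ equal to Lebesgue measure on $H$. We obtain $z_0,\dots,z_d$, a set $Z\subset H$, and $F_2=F_1\cap(Z\times\Delta(z))$ with
\[
 |Z|\gtrapprox1,\qquad|F_2|\gtrapprox\omega .
\]
If $(u,x)\in Z^s$, then for each $i$ the point $x-uz_i$ lies in
\[
 P_i=\bigl\{y\in\R^d:|\{r:(r,y+rz_i)\in H^s\}|\ge\tau\bigr\},
 \qquad|P_i|\le|H^s|/\tau .
\]
Use the coordinates $(u,x)=\sum_jc_j(1,z_j)$, which have Jacobian $J=J(z)$. The expression $x-uz_i=\sum_{j\ne i}c_j(z_j-z_i)$ has Jacobian $J$ as a function of $(c_j)_{j\ne i}$. By the Loomis--Whitney inequality \cite{LW}, the $d$-th power of the volume of a set in $\R^{d+1}$ is at most the product of the measures of its projections to the coordinate hyperplanes. Hence $(|Z^s|/J)^d\le\prod_i(|P_i|/J)$, and
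\[
 J|Z^s|^d\le(|H^s|/\tau)^{d+1}\le K\omega|H^s|^d .
\]
Taking $d$-th roots and integrating in $s$ gives $J|Z|^d\le K\omega$. Therefore
\begin{equation}\label{eq:det}
 J\lessapprox\omega .
\end{equation}

\smallskip
\emph{One bush in each slice.}
Let $Z'$ be the set of $X\in H$ whose fibre in $F_2$ has measure at least $|F_2|/2$. Since $|H|\le1$, we have $|Z'|\ge|F_2|/(2\omega)\gtrapprox1$. Put
\[
 \Lambda=\{(r,rm):|r|\le h,\ m\in\Delta(z)\}.
\]
At least $\tau/4$ of the measure in \eqref{eq:near} lies in $|r|\ge\tau/8$. For $(u,s,x)\in Z'$, the Jacobian $|r|^d$ therefore gives
\[
 |H^s\cap((u,x)+\Lambda)|\ge\frac{|F_2|}2\cdot\frac\tau4\Bigl(\frac\tau8\Bigr)^d=:2b,
 \qquad b\gtrapprox\omega\tau^{d+1}.
\]
The left side is continuous in $(u,x)$. Let $\Sigma$ be the set of $s$ for which it exceeds $b$ at some rational point, and let $(u(s),x(s))$ be the first such point in a fixed enumeration. These choices are Borel, and $s\in\Sigma$ whenever $(u,s,x)\in Z'$. Consequently
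\[
 b|\Sigma|\le|H|\le1,\qquad|Z'|\le K\omega\tau^{d+1}|\Sigma|,
\]
so $b|\Sigma|\approx1$. Define
\[
 \begin{gathered}
 A=\{(u,s):s\in\Sigma,\ |u-u(s)|\le h\},\\
 \gamma(u,s)=x(s)+(u-u(s))z_0,\qquad V=h(\Delta(z)-\Delta(z)).
 \end{gathered}
\]
Then $|A|\le2h/b\lessapprox(\omega\tau^d)^{-1}$, and $|V|\lessapprox\omega\tau^d$ by \eqref{eq:det}. For $s\in\Sigma$, each point $(u,x)$ of $(u(s),x(s))+\Lambda$ satisfies $(u,s)\in A$ and $x\in\gamma(u,s)+V$. The set in the conclusion thus has measure at least $b|\Sigma|\gtrapprox1$.
\end{proof}

The map $\gamma$ has no regularity in $s$ at this stage. The planes will allow us to replace it by an affine map.

\section{The local estimate for planes}\label{sec:local}

We first treat sets that have a definite thickness in the $x$ variables.

\begin{proposition}\label{prop:thick}
There is $c=c(n)\in(0,\frac1{3n}]$ with the following property. Let
\begin{equation}\label{eq:local-hyp}
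 R\ge2,\qquad\eta\ge R^{-1},\qquad E\subset B(0,R),\qquad|E|\le1,\qquad\beta(E)\le\eta .
\end{equation}
Let $E_0$ be an open set such that $(t,x+w)\in E$ whenever $(t,x)\in E_0$ and $|w|\le1/R$. Then, for every $\epsilon>0$,
\[
 \norm{\cM\one_{E_0}}_{L^n(Q^k)}\lesssim_\epsilon R^\epsilon\eta^c .
\]
\end{proposition}

The proof occupies the next three subsections. Fix $\epsilon>0$ and $0<\lambda\le(2R)^k$, and put
\[
 \Omega=\{M\in Q^k:\lambda<\cM\one_{E_0}(M)\le2\lambda\},\qquad\alpha=\lambda^n|\Omega| .
\]
Assume for now that $\alpha\ge1/R$. We use the notation $\lessapprox$ with
\[
 K=R^\epsilon\max\{1,\alpha^{-1}\}.
\]
In this section the constant in front of $K^C$ may depend on $\epsilon$, but the exponent $C$ depends only on $n$.

\subsection{Effective volumes}

By Fatou's lemma, $\cS\one_{E_0}$ is lower semicontinuous. For $M\in\Omega$, let $y_0(M)$ be the first rational point at which $\cS\one_{E_0}(M,\cdot)>\lambda$, and put
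\[
 A_M=\{t:(t,y_0(M)+Mt)\in E_0\},\qquad\lambda<|A_M|\le2\lambda .
\]
Choose $M$ uniformly in $\Omega$, then $t$ uniformly in $A_M$, and choose $w$ with density $\phi_{1/R}$, independently of $(M,t)$. Define
\[
 y=y_0(M)+w,\qquad x_j=y+\sum_{i\ge j}t_im_i\quad(1\le j\le k),\qquad X=(t,x_1).
\]
Thus $x_j\in\R^d$, and $X$ is a random point of $E$. We abbreviate $(m_1,\dots,m_{j-1})$ to $m_{<j}$, and similarly for other ranges of indices.

Consider the finitely many subtuples $U$ of $(m_1,\dots,m_k,t_1,\dots,t_k,x_j)$, for $1\le j\le k$. The full tuple is the image of $(M,t,w)$ under a measure-preserving shear. Its density is $O(R^d/(\lambda|\Omega|))$, which is at most $R^C$ because $\lambda|\Omega|=\alpha\lambda^{1-n}$. It takes values in a ball of radius $O(R)$. Hence each $U$ has a density $\rho_U\le R^C$. Moreover, if $C'$ is large, then with probability at least $1/2$ we have $\rho_U(U)\ge R^{-C'}$ for all $U$.

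By pigeonholing, there are an event $G$ and powers of two $v(U)$ such that
\begin{equation}\label{eq:G}
 \kappa:=\Prob(G)\ge(C\log R)^{-C}\gtrapprox1,\qquad
 1\le v(U)\rho_U(U)<2\quad\text{on }G\text{, for all }U.
\end{equation}
We call the number $v(U)$ the effective volume of $U$. Set $v(\varnothing)=1$ and $v(U\mid W)=v(U,W)/v(W)$. On $G$, the conditional density $\rho(U\mid W)$ is within a factor two of $1/v(U\mid W)$.

Conditioning essentially decreases effective volume:
\begin{equation}\label{eq:mono}
 v(U\mid W,W')\lessapprox v(U\mid W).
\end{equation}
Indeed, integrating first in $U$ shows that the event $\rho(U\mid W,W')\le\frac\kappa2\rho(U\mid W)$ has probability at most $\kappa/2$. The opposite inequality therefore holds somewhere on $G$, and this gives \eqref{eq:mono}. Since $X\in E$, we also have $\kappa\le2|E|/v(X)$, so
\begin{equation}\label{eq:vX}
 v(X)\lessapprox1 .
\end{equation}
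Finally, put $a_j=v(t_j\mid t_{>j},M)$ and $\omega_j=v(m_j\mid m_{<j})$. Their products telescope to
\begin{equation}\label{eq:products}
 \prod_ja_j=v(t\mid M)\asymp\lambda,\qquad\prod_j\omega_j=v(M)\asymp|\Omega| .
\end{equation}

\subsection{Slicing and projection}

Each column of $M$ contributes one application of the Kakeya estimate.

\begin{lemma}\label{lem:chain}
For $1\le j\le k$,
\[
 \omega_ja_j^d\lambda\lessapprox v(X\mid m_{<j}).
\]
\end{lemma}

\begin{proof}
Put $W=(m_{<j},t_{>j})$ and $Y=(t_j,x_j)$. We first show that
\begin{equation}\label{eq:one-step}
 v(m_j\mid W)\,a_j^{d+1}\lessapprox v(Y\mid W).
\end{equation}
For each value of $W$, let $S_W\subset\R^{1+d}$ be the set on which the conditional density of $Y$ is at least $1/(2v(Y\mid W))$. Then $|S_W|\le2v(Y\mid W)$, and $Y\in S_W$ on $G$.

Given $(M,t_{>j})$, the value of $W$ is fixed and $Y=(t_j,z+t_jm_j+w)$ with a fixed $z$. The variables $t_j$ and $w$ are conditionally independent, and on $G$ the conditional density of $t_j$ is at most $2/a_j$. Hence
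\[
 \Prob(G\mid M,t_{>j})\le\frac2{a_j}\cK_{R,1/R}\one_{S_W}(m_j).
\]
It follows that, on a part of $G$ of probability at least $\kappa/2$, the column $m_j$ belongs to
\[
 \Theta_W=\{m\in Q:\cK_{R,1/R}\one_{S_W}(m)\ge\kappa a_j/4\}.
\]
Theorem~\ref{thm:kakeya} gives $|\Theta_W|\lessapprox a_j^{-d-1}v(Y\mid W)$, uniformly in the value of $W$. Since $\rho(m_j\mid W)\le2/v(m_j\mid W)$ on $G$, we obtain
\[
 \frac\kappa2\le\frac{2\sup|\Theta_W|}{v(m_j\mid W)},
\]
which proves \eqref{eq:one-step}.

The tuples $(m_{<j},t,x_1)$ and $(m_{<j},t,x_j)$ differ by a measure-preserving shear, so they have the same effective volume. Therefore
\begin{equation}\label{eq:factor}
 v(X\mid m_{<j})=v(t_{>j}\mid m_{<j})\,v(Y\mid W)\,v(t_{<j}\mid Y,W).
\end{equation}
By \eqref{eq:mono},
\[
 v(t_{>j}\mid m_{<j})\,v(m_j\mid W)=\omega_j\,v(t_{>j}\mid m_{\le j})
 \gtrapprox\omega_j\,v(t_{>j}\mid M)=\omega_j\prod_{i>j}a_i .
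\]
Given $(t_{\ge j},M)$, the variable $x_j$ is a translate of $w$ and is independent of $t_{<j}$. Another use of \eqref{eq:mono} gives
\[
 v(t_{<j}\mid Y,W)\gtrapprox v(t_{<j}\mid t_{\ge j},M,x_j)\asymp v(t_{<j}\mid t_{\ge j},M)=\prod_{i<j}a_i .
\]
Insert \eqref{eq:one-step} and the last two displays in \eqref{eq:factor}, and use \eqref{eq:products}.
\end{proof}

Put $b_j=\omega_ja_j^d\lambda$. Lemma~\ref{lem:chain} and \eqref{eq:mono}--\eqref{eq:products} give
\[
 b_j\lessapprox v(X\mid m_{<j})\lessapprox v(X)\lessapprox1,\qquad
 \prod_{j=1}^kb_j\asymp|\Omega|\lambda^{d+k}=\alpha\ge K^{-1}.
\]
Thus $\alpha\lessapprox1$, and $b_j\approx1$ for every $j$. Using $j=1$ and $j=2$, we conclude that
\begin{equation}\label{eq:tight}
 \alpha\approx1,\qquad\omega_1a_1^d\lambda\approx1,\qquad v(X\mid m_1)\approx v(X)\approx1 .
\end{equation}
The last relation, which needs $k\ge2$, says that the point $X$ is nearly independent of the slope $m_1$.

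\subsection{Construction of an ellipsoid}

The relations \eqref{eq:tight} supply the hypotheses of Lemma~\ref{lem:lines}. A second selection of a simplex then straightens the resulting graph.

\begin{lemma}\label{lem:ellipsoid}
Under the standing assumptions, $\beta(E)\gtrapprox1$.
\end{lemma}

\begin{proof}
\emph{The lines.}
Let $H$ consist of the points $(u,s,x)\in E$ for which
\[
 1\le v(X)\rho_X(u,s,x)<2,\qquad
 \iint\rho_X(u',s,x')\dd u'\dd x'<\frac2{v(t_{>1})},
\]
and let $\Theta=\{m:1\le\omega_1\rho_{m_1}(m)<2\}$. Almost surely on $G$ we have $X\in H$ and $m_1\in\Theta$. Hence $\omega=|\Theta|$ satisfies $\kappa\omega_1/2\le\omega\le\omega_1$. Put $\tau=\kappa a_1/4$. By \eqref{eq:tight},
\begin{equation}\label{eq:H}
 \omega\tau^d\lambda\approx1,\qquad\rho_X\approx1\quad\text{on }H .
\end{equation}
Since $v(t_{>1})\gtrapprox v(t_{>1}\mid M)\asymp\lambda/a_1$, every slice satisfies
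\[
 |H^s|\le\frac{2v(X)}{v(t_{>1})}\lessapprox\frac{a_1}\lambda\approx\omega\tau^{d+1}.
\]
Given $(M,w,t_{>1})$, the point $X$ moves along a line of slope $m_1$ in one slice, and $\ell_H(X,m_1)$ is fixed. On $G$ the conditional density of $t_1$ is at most $2/a_1$, so
\[
 \Prob(G\mid M,w,t_{>1})\le2\ell_H(X,m_1)/a_1 .
\]
Thus $\ell_H(X,m_1)\ge\tau$ on a part of $G$ of probability at least $\kappa/2$. On that part, $(X,m_1)$ lies in the set $F$ of Lemma~\ref{lem:lines}, and its density is at most $2/v(X,m_1)$. By \eqref{eq:tight},
\[
 |F|\ge\tfrac\kappa4v(X,m_1)=\tfrac\kappa4\omega_1v(X\mid m_1)\gtrapprox\omega .
\]
This verifies \eqref{eq:line-hyp} with $C_\epsilon K^C$ in place of $K$. Lemma~\ref{lem:lines} and \eqref{eq:H} give $A,\gamma,V$ such that the set $H'=\{(t,x)\in H:t\in A,\ x\in\gamma(t)+V\}$ satisfies
\begin{equation}\label{eq:graph}
 |A|\lessapprox\lambda,\qquad|V|\lessapprox\lambda^{-1},\qquad\Prob(X\in H')\gtrapprox1 .
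\end{equation}

\smallskip
\emph{The planes.}
Let $\mu$ be the law of $(M,y)$, let $\nu$ be normalized Lebesgue measure on $A$, and put
\[
 F'=\{((M,y),t):t\in A_M,\ (t,y+Mt)\in H'\}.
\]
On $F'$, the law of $((M,y),t)$ is comparable to $\lambda^{-1}|A|\,(\mu\times\nu)$. Hence \eqref{eq:graph} implies $|A|\approx\lambda$ and $(\mu\times\nu)(F')\gtrapprox1$. Apply Lemma~\ref{lem:simplex} with $l=k$. It gives $z_0,\dots,z_k\in A$ and a set $Z$ of pairs $(M,y)$ with
\begin{equation}\label{eq:event}
 \mu(Z)\ge\Prob\bigl((M,y)\in Z,\ t\in\Delta(z),\ X\in H'\bigr)\gtrapprox1
\end{equation}
and
\begin{equation}\label{eq:vertices}
 y+Mz_i\in\gamma(z_i)+V\qquad\bigl((M,y)\in Z,\ 0\le i\le k\bigr).
\end{equation}
By \eqref{eq:vertices}, each of the $k$ vectors $M(z_i-z_0)$ lies in a fixed translate of $2V$. The matrices with this property form a set of measure $|2V|^kJ(z)^{-d}$. Since $M$ is uniform in $\Omega$ and $\mu(Z)\gtrapprox1$,
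\[
 J(z)^d\lessapprox\frac{|V|^k}{|\Omega|}\lessapprox\frac{\lambda^{-k}}{|\Omega|}=\frac{\lambda^d}\alpha\lessapprox\lambda^d .
\]
Let $\Gamma:\R^k\to\R^d$ be the affine map with $\Gamma(z_i)=\gamma(z_i)$. The convex body
\[
 \cC=\{(t,x):t\in\Delta(z),\ x-\Gamma(t)\in(k+1)V\}
\]
has volume $\asymp J(z)|V|\lessapprox1$. Points of $\Delta(z)$ have barycentric coordinates in $[-1,1]$, so \eqref{eq:vertices} shows that $X\in\cC$ on the event in \eqref{eq:event}. By \eqref{eq:H},
\[
 |E\cap\cC|\ge|H\cap\cC|\gtrapprox\Prob(X\in H\cap\cC)\gtrapprox1 .
\]
The lemma follows from \eqref{eq:john}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:thick}]
Since $\beta(E)\le1$, we may assume $\eta\le1$. If $\alpha\ge1/R$, then \eqref{eq:tight} and Lemma~\ref{lem:ellipsoid} give
\[
 \alpha\lesssim_\epsilon K^{C_0},\qquad1\lesssim_\epsilon K\eta^{1/C_0}
\]
for some $C_0=C_0(n)\ge3$. When $\alpha\le1$, insert $K=R^\epsilon/\alpha$ in the second inequality. When $\alpha>1$, multiply the two inequalities and use $K=R^\epsilon$. In both cases
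\[
 \lambda^n|\Omega|=\alpha\lesssim_\epsilon R^{(C_0+1)\epsilon}\eta^{1/C_0}.
\]
This also holds if $\alpha<1/R$, because $1/R\le\eta\le1$. Now $\cM\one_{E_0}\le(2R)^k$. Summing over the dyadic $\lambda$ between $1/R$ and $(2R)^k$ gives
\[
 \norm{\cM\one_{E_0}}_n^n\lesssim_\epsilon R^{-n}+(\log R)R^{(C_0+1)\epsilon}\eta^{1/C_0}.
\]
As $\epsilon$ is arbitrary, the proposition holds with $c=1/(nC_0)$.
\end{proof}

\subsection{Removal of the thickness}

From now on $c$ is the exponent of Proposition~\ref{prop:thick}. Smoothing lets us replace an arbitrary set by sets whose thickness is a power of $R$.

\begin{proposition}\label{prop:local}
Under \eqref{eq:local-hyp}, for every $\epsilon>0$,
\[
 \norm{\cN\one_E}_n\lesssim_\epsilon R^\epsilon\eta^c .
\]
\end{proposition}

\begin{proof}
It suffices to estimate $\cM\one_E$. Split $E$ into two parts of measure at most $1/2$. Enlarge each to an open subset of $B(0,R)$, adding measure at most $\min\{\eta,1/2\}$. At the cost of doubling $\eta$, we may thus assume that $E$ is open.

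Put $f=\one_E$ and $\delta=R^{-2n(k+1)}$. Openness gives $f\le\liminf_jf_{2^{-j}\delta}$ at every point. By Fatou's lemma on each plane,
\[
 \cM f\le\cM f_\delta+\sum_{j\ge0}\sup_y\bigl|\cS(f_{2^{-j-1}\delta}-f_{2^{-j}\delta})(\cdot,y)\bigr| .
\]
Lemma~\ref{lem:smooth} bounds the $L^n$ norm of the sum by $CR^k\delta^{1/(2n)}=C/R\lesssim\eta^c$.

For $i\ge1$, put $L=3^d2^i$ and
\[
 O_i=\{f_\delta>2^{-i}\},\qquad O_i^+=\{f*\phi_{3\delta}>1/L\}\subset B(0,2R).
\]
The set $O_i$ is open because $f_\delta$ is lower semicontinuous. For $|w|\le\delta$ we have $f_\delta(t,x)\le3^d(f*\phi_{3\delta})(t,x+w)$. Hence $(t,x+w)\in O_i^+$ whenever $(t,x)\in O_i$. Chebyshev's inequality gives $|O_i^+|\le L$. Together with \eqref{eq:john}, it also gives, for each ellipsoid $\cB$ of volume $L$,
\[
 L^{-1}|O_i^+\cap\cB|\le\int_{\cB}f*\phi_{3\delta}\le\sup_{a\in\R^n}|E\cap(\cB+a)|\lesssim L\eta .
\]
Proposition~\ref{prop:thick} therefore applies to the pair $L^{-1/n}O_i\subset L^{-1/n}O_i^+$, with $2RL/\delta$ in place of $R$ and $CL\eta$ in place of $\eta$. Undoing the dilation, we get
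\[
 \norm{\cM\one_{O_i}}_n\lesssim_{\epsilon'}L^{k/n}(RL/\delta)^{\epsilon'}(L\eta)^c .
\]
For $\epsilon'\le1/(3n)$, the total exponent of $L$ is at most $1-1/(3n)$. Since $f_\delta\le\sum_{i\ge1}2^{1-i}\one_{O_i}$, summation gives $\norm{\cM f_\delta}_n\lesssim_{\epsilon'}(R/\delta)^{\epsilon'}\eta^c$. Choose $\epsilon'$ so that $(R/\delta)^{\epsilon'}\le R^\epsilon$.
\end{proof}

The remaining loss depends on the diameter of $E$. We next exchange it for a loss that depends on a number of ellipsoids.

\section{Passage to the global estimate}\label{sec:global}

For an ellipsoid $\cB$, let $r\cB$ denote its dilate about its own centre. For unit ellipsoids, define
\[
 D(\cB,\cB')=\log\min\{r\ge1:\cB\subset r\cB',\ \cB'\subset r\cB\}.
\]
An inclusion between ellipsoids is preserved when both are dilated by the same $r\ge1$. To see this, centre the larger one at the origin and use
\[
 a+rb=\tfrac{r+1}2(a+b)-\tfrac{r-1}2(a-b),
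\]
where $a$ is the centre of the smaller one. It follows that $D$ is a metric. It is invariant under volume-preserving affine maps.

\subsection{Separated ellipsoids}

Few directions admit a plane that has a large section in each of two distant ellipsoids.

\begin{lemma}\label{lem:separated}
There is $c_1=c_1(n)>0$ such that all unit ellipsoids satisfy
\[
 \norm{\cN(\one_{\cB},\one_{\cB'})}_n\lesssim e^{-c_1D(\cB,\cB')}.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:affine}, we may assume that $\cB$ is a ball centred at the origin and that
\[
 \cB'=\{X:A(X-a)\in\cB\},\qquad A=\operatorname{diag}(\sigma_1,\dots,\sigma_n),
\]
with $\sigma_1\ge\dots\ge\sigma_n>0$ and $\det A=1$. Put $\chi=\sigma_1/\sigma_n$. Then $\norm A,\norm{A^{-1}}\le\chi$, and hence
\begin{equation}\label{eq:distance}
 e^{D(\cB,\cB')}\lesssim\chi(1+|a|).
\end{equation}
Write $h=\cN(\one_{\cB},\one_{\cB'})$. Sections of $\cB$ are bounded, so $h\lesssim1$.

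Let $P(\pi)$ be the Jacobian of the orthogonal projection from $\pi$ to the first $k$ coordinates. By \eqref{eq:affine}, $h(\pi)\lesssim J_A(\pi)^{-1}$. The Cauchy--Binet formula and $\det A=1$ give
\[
 J_A(\pi)\ge\sigma_1\cdots\sigma_kP(\pi),\qquad
 (\sigma_1\cdots\sigma_k)^n=\prod_{i\le k<j}\frac{\sigma_i}{\sigma_j}\ge\chi .
\]
In each chart, $P$ is comparable to the modulus of a fixed nonzero polynomial in $M$. Thus $\{P\le\zeta\}$ has measure $O(\zeta^{c_2})$ for some $c_2=c_2(n)\in(0,1]$. Taking $\zeta=\chi^{-1/(2n)}$ yields
\begin{equation}\label{eq:shape}
 \int h^n\dd\pi\lesssim\zeta^{c_2}+\chi^{-1}\zeta^{-n}\lesssim\chi^{-c_2/(2n)}.
\end{equation}
If $h(\pi)>0$, some translate of $\pi$ meets both ellipsoids, so $a$ lies within $O(\chi)$ of $\pi$. By rotation invariance,
\begin{equation}\label{eq:position}
 \int h^n\dd\pi\lesssim\chi/(1+|a|).
\end{equation}
Combine \eqref{eq:distance} with \eqref{eq:shape} when $1+|a|\le\chi^2$, and with \eqref{eq:position} otherwise.
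\end{proof}

\subsection{Sparse families of clusters}

The following lemma plays the part of the sparse covering in \cite{tao} and \cite[Section~3]{chung}. Its proof is the ball-growing argument of Awerbuch \cite{awerbuch}, which needs no doubling property.

\begin{lemma}\label{lem:clusters}
Let $N\ge2$ and $L\ge1$ be integers, and let $s>0$. A metric space with at most $N$ points can be partitioned into at most $1+N^{1/L}\log N$ families, and each family into clusters, with the following properties. Each cluster lies within distance $Ls$ of one of its points. Points in different clusters of the same family are more than $s$ apart.
\end{lemma}

\begin{proof}
Choose a point, and let $I_l$ be the closed ball of radius $ls$ about it. Since $\#I_0=1$ and $\#I_L\le N$, some $l<L$ has $\#I_{l+1}\le N^{1/L}\#I_l$. Make $I_l$ a cluster, set $I_{l+1}\setminus I_l$ aside, and repeat within the complement of $I_{l+1}$ until no points remain. These clusters are more than $s$ apart and contain a proportion at least $N^{-1/L}$ of the points. They form the first family. Start again with the points set aside. After $T$ families, at most $N\exp(-TN^{-1/L})$ points are left, and this is less than one for $T>N^{1/L}\log N$.
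\end{proof}

On each cluster the local loss is a small power of $N$, which the gain absorbs.

\begin{proposition}\label{prop:piece}
Let $N\ge2$ be an integer. Suppose that $E$ is covered by at most $N$ unit ellipsoids and that $|E|\le1$ and $\beta(E)\le2/N$. Then
\[
 \norm{\cN\one_E}_n\lesssim N^{-c/2}.
\]
\end{proposition}

\begin{proof}
Partition $E$ into sets $E_i\subset\cB_i$, where the $\cB_i$ are distinct unit ellipsoids. Apply Lemma~\ref{lem:clusters} to them with
\[
 L=\lceil4/c\rceil,\qquad s=3c_1^{-1}\log N .
\]
Fix a family. For each of its clusters $I$, put $E_I=\bigcup_{i\in I}E_i$, and let $E'=\bigcup_IE_I$. Given a plane, choose an ellipsoid $\cB_j$ of the family with the largest section. For $i$ outside the cluster of $j$, the section of $E_i$ is at most the smaller of the sections of $\cB_i$ and $\cB_j$. Hence
\begin{equation}\label{eq:sparse}
 \cN\one_{E'}\le\max_I\cN\one_{E_I}+\sum_{D(\cB_i,\cB_j)>s}\cN(\one_{\cB_i},\one_{\cB_j}).
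\end{equation}
By Lemma~\ref{lem:separated}, the sum has norm $O(N^2e^{-c_1s})=O(N^{-1})$.

Put $v_I=\max\{|E_I|,1/N\}$, so that $v_I\le1$ and $\sum_Iv_I\le2$. There is $i\in I$ with $E_I\subset e^{Ls}\cB_i$. Apply an affine map that multiplies volumes by $1/v_I$ and takes $\cB_i$ to a ball centred at the origin. The image of $E_I$ satisfies \eqref{eq:local-hyp} with
\[
 R=CN^{1+3L/c_1},\qquad\eta=\frac2{Nv_I},
\]
because the preimage of a unit ellipsoid is contained in a unit ellipsoid. Proposition~\ref{prop:local} and Lemma~\ref{lem:affine} give
\[
 \norm{\cN\one_{E_I}}_n\lesssim_\epsilon v_I^{k/n}R^\epsilon(Nv_I)^{-c}\le v_I^{1/n}R^\epsilon N^{-c},
\]
since $k/n-c\ge1/n$. Choose $\epsilon=\epsilon(n)$ so that $R^\epsilon\lesssim N^{c/8}$. Bounding the maximum in \eqref{eq:sparse} by the $\ell^n$ norm, we obtain $\norm{\cN\one_{E'}}_n\lesssim N^{-7c/8}$. The number of families is $O(N^{c/4}\log N)=O(N^{3c/8})$, and the triangle inequality finishes the proof.
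\end{proof}

Letting $N\to\infty$ shows that $\cN\one_E=0$ almost everywhere when $E$ is a null subset of a unit ellipsoid. By countable subadditivity, the same holds for every null set. In particular, $\cN$ is well defined on equivalence classes of functions.

\subsection{Summation over the levels of concentration}

A greedy selection of ellipsoids splits any set into pieces of the kind just considered.

\begin{proof}[Proof of Theorem~\ref{thm:gain}]
By dilation, assume $|E|=1$, and put $F_0=E$. Given $F_{j-1}$, remove unit ellipsoids from it one at a time, as long as some unit ellipsoid meets the remaining set in measure greater than $2^{-j}$. The process stops after fewer than $2^j$ steps. Let $F_j$ be the remaining set, and put $E_j=F_{j-1}\setminus F_j$.

Then $\beta(F_j)\le2^{-j}$ for all $j\ge0$. The set $E_j$ is covered by at most $2^j$ unit ellipsoids and has $\beta(E_j)\le2^{1-j}$. It is empty unless $2^{-j}<\beta(E)$. The intersection of the $F_j$ meets every unit ellipsoid in measure zero and is therefore null. Proposition~\ref{prop:piece} with $N=2^j$ gives
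\[
 \norm{\cN\one_E}_n\le\sum_{j\ge1}\norm{\cN\one_{E_j}}_n
 \lesssim\sum_{2^{-j}<\beta(E)}2^{-cj/2}\lesssim\beta(E)^{c/2}.
\]
This is the assertion with $\theta=c/2$.
\end{proof}

The concentration factor is at most one, so \eqref{eq:sets} holds. The other two theorems follow from it.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Necessity is Proposition~\ref{prop:nec}. If \eqref{eq:region} holds, then \eqref{eq:sets} gives
\[
 \norm{\cN f}_q\le\norm{\cN f}_n
 \le\sum_{j\in\mathbb Z}2^{j+1}\norm{\cN\one_{\{|f|>2^j\}}}_n
 \lesssim\sum_{j\in\mathbb Z}2^j|\{|f|>2^j\}|^{k/n}
 \asymp\norm f_{L^{n/k,1}}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:oberlin}]
If $E$ lies in the unit ball, then $\cN\one_E\lesssim1$. For $n/k\le p<\infty$, inequality \eqref{eq:sets} therefore gives
\[
 \int(\cN\one_E)^{kp}\dd\pi\lesssim_p\int(\cN\one_E)^n\dd\pi\lesssim|E|^k .
\]
Summing over level sets as above shows that $\cN$ maps $L^{p,1}$ of the unit ball into $L^{kp}$. Given $p>n/k$, use this at one exponent on each side of $p$. The Marcinkiewicz theorem for Lorentz spaces \cite[Chapter~V]{SW} shows that the sublinear operator $\cN$ maps $L^p$ of the unit ball into $L^{kp,p}\subset L^{kp}$. H\"older's inequality covers $q<kp$, and this proves (i).

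For (ii), choose $f_j\in C_c(\R^n)$ with $\sum_j\norm{f-f_j}_{L^{n/k,1}}<\infty$. By Theorem~\ref{thm:main}, almost every $\pi$ satisfies $\cN f(\pi)<\infty$ and $\cN(f-f_j)(\pi)\to0$. For such $\pi$, the continuous functions $y\mapsto\int_{\pi+y}f_j$ converge uniformly to $y\mapsto\int_{\pi+y}f$.
\end{proof}

\end{document}
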